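\documentclass{llncs}
\usepackage{cite,microtype}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\let\doendproof\endproof
\renewcommand\endproof{~\hfill$\qed$\doendproof}
\newcommand{\ii}{\mathrm{i}}

\title{A Superquadratic Lower Bound on Delaunay Triangulations of Points Moving at Unit Speed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle
\begin{abstract}
We prove that $n$ points in the plane, each moving along a line at unit speed, can cause $\Omega\bigl(n^2\alpha(n)\bigr)$ flips of their Delaunay triangulation, so that the number of flips is not $O(n^2)$. The same lower bound holds for the $L_1$ and $L_\infty$ metrics, where it is tight.
\end{abstract}

\section{Introduction}

In the \emph{kinetic Delaunay triangulation problem}, $n$ points move in the plane, and one asks how many discrete changes their Delaunay triangulation (or, dually, their Voronoi diagram) can undergo. In its best-known form, Problem~2 of The Open Problems Project~\cite{TOPP}, each point moves along a straight line at unit speed. Roughly cubic upper bounds were found in the early 1990s~\cite{FuLee,GMR}, and Rubin~\cite{Rubin} reduced the bound for unit speeds to $O(n^{2+\varepsilon})$ for every $\varepsilon>0$. The best known lower bound has remained $\Omega(n^2)$~\cite{SA,Rubin}, leaving open whether the true answer is exactly quadratic. In this paper we show that it is not: the number of changes can be $\Omega\bigl(n^2\alpha(n)\bigr)$, where $\alpha$ is the inverse Ackermann function. We prove the same lower bound for the $L_1$ and $L_\infty$ metrics. There it matches an upper bound of Chew~\cite{Chew}, and determines the worst case to within a constant factor.

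Questions of this type go back to Atallah~\cite{Atallah}, and they govern the cost of \emph{kinetic data structures}~\cite{BGH}, which maintain a geometric structure by repairing it whenever it changes. A Delaunay triangulation is easy to repair, so the main difficulty in analyzing its maintenance is to count the repairs. For polygonal distance functions, near-quadratic upper bounds are known for all algebraic motions of bounded degree~\cite{Chew,AKRS}. Their slowly growing extra factors come from Davenport--Schinzel sequences~\cite{SA}. Hart and Sharir~\cite{HS} proved that these sequences can have superlinear length, but it is a separate matter whether a given family of geometric objects is flexible enough to produce such a sequence. Wiernik and Sharir~\cite{WS} showed that line segments are: their lower envelope can have $\Omega\bigl(n\alpha(n)\bigr)$ pieces. The earlier result closest to ours is that of Chew, Kedem, Sharir, Tagansky, and Welzl~\cite{CKSTW}, who showed that the Voronoi diagram of $n$ lines in space, under a polyhedral distance function, can have complexity $\Omega\bigl(n^2\alpha(n)\bigr)$. In the Euclidean kinetic problem there are no endpoints or corners to work with, and a unit-speed trajectory has only three degrees of freedom.

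The main idea of our proof is to lay out a superlinear sequence on a logarithmic time axis, where three numbers suffice to control each of its symbols: a start time, an end time, and a priority. Exponentiating time turns this layout into $n$ functions of the form $(a-bt)/(t-x)^2$ whose maximum changes $\Omega\bigl(n\alpha(n)\bigr)$ times. These are the functions that measure how far unit-speed points intrude into a certain expanding circle, as seen from a moving point of that circle. We then replace this one point by a cluster of $n$ points, so that each change of the maximum forces $\Omega(n)$ flips. The double recursion behind the layout is that of Hart and Sharir, in the form used in Shor's simplification of the construction for segments~\cite{SA,Matousek}. Multiplying events by a tight cluster is a standard device, and linearly moving points that remain cocircular were used by Agarwal, Guibas, Hershberger, and Veach~\cite{AGHV} for a quadratic lower bound on kinetic convex hulls. Our contribution is the three-parameter form of the recursion and its realization by unit-speed motion.

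\section{Background and preliminaries}

The \emph{Delaunay triangulation} of a finite planar point set, with no three points collinear and no four cocircular, consists of the triangles whose circumcircles have all the other points outside them. A \emph{unit-speed point} is a function $p(t)=p(0)+tv$ with $|v|=1$. A set of unit-speed points is in \emph{general position} if no two ever coincide, and there are only finitely many times at which three are collinear or four are cocircular, with only one such triple or quadruple at each of these times. Under this assumption, the triangulation changes in only two ways~\cite{GMR,Rubin}. When a point joins or leaves the convex hull, one triangle disappears or appears. When four points lie on an empty circle there is a \emph{flip}, in which one diagonal of their quadrilateral replaces the other, destroying two triangles. Between changes, every triangle keeps its orientation.

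General position can always be achieved by an arbitrarily small perturbation that keeps all speeds equal to one. Indeed, the motions of $n$ unit-speed points form a space of dimension $3n$, and the pairs of a motion and a time form a space of dimension $3n+1$. When the time and the directions are fixed, the positions at that time are still arbitrary. Therefore the pairs with two coincident points, or with two different degenerate subsets, form a semialgebraic set of codimension at least two. (In the second case, one subset has a point that is not in the other, and this point is confined to a line or circle.) The projection of this set to the space of motions is nowhere dense. So is the set of motions that are degenerate at time zero, and for all other motions each degeneracy occurs only at roots of a nonzero polynomial.

We use the following version of the Ackermann function~\cite{SA}. Let $A_1(m)=2m$, and for $k\ge 2$ let $A_k(1)=2$ and $A_k(m)=A_{k-1}\bigl(A_k(m-1)\bigr)$. This function is nondecreasing in both arguments, and $A_2(m)=2^m$. Its inverse is
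\[
\alpha(n)=\min\{k : A_k(k)\ge n\}.
\]
It tends to infinity, and $\alpha(\lfloor n/3\rfloor)\ge\alpha(n)-1$ for all large $n$.

\section{Recursive schedules}

We begin with a competition that involves no geometry. A \emph{token} $j$ has a \emph{lifetime} $[s_j,e_j]$, during which it is \emph{alive}, and a \emph{key}, a strictly increasing finite sequence of positive real numbers. We write $D_j$ for the last entry of the key. A \emph{token system} is a finite set of tokens whose keys all have the same length.

If tokens $j$ and $u$ have different keys, consider the first position where the keys differ. The token with the larger entry in this position \emph{outranks} the other, and we let $d(j,u)$ be the smaller of the two entries. If the keys are equal, neither token outranks the other and we let $d(j,u)=D_j$. In both cases $d(j,u)\le D_j$.

Informally, a newly started token defeats an older one for a period of length $d(j,u)$, after which rank decides between them. Formally, $j$ \emph{wins} at time $\lambda$ if $s_j<\lambda<e_j-D_j$ and every other token $u$ that is alive at time $\lambda$ satisfies one of the following two conditions:
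\begin{description}
\item[(A)] $s_u<s_j$ and $\lambda-s_j<d(j,u)$.
\item[(B)] $j$ outranks $u$, and $\lambda-s_u>d(j,u)$.
\end{description}
There may be times at which no token wins. A \emph{switch} is a closed interval whose two endpoints are won by different tokens. Wins are preserved by translating all times, and by multiplying all times and key entries by the same positive number. Because the inequalities are strict and the lifetimes are closed, any finite set of wins is also preserved by sufficiently small changes to the start times.

Our recursion uses token systems with additional structure. A \emph{$(k,m)$-schedule} has two or more \emph{pack times}, any two of which differ by more than one. For each pack time $x$ it has a \emph{pack} of $m$ tokens that start at $x$, and it has no other tokens. We call $[x,x+1]$ the \emph{opening} of this pack, and we allow $m=0$. We require the following properties:
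\begin{description}
\item[(S1)] The keys have length $k+1$, and in each pack their first entries are $1,1/2,\dots,1/m$. The token with first entry $1/i$ is said to have \emph{type} $i$.
\item[(S2)] Every token has $e_j>s_j+D_j+1$.
\item[(S3)] If there are $N$ tokens, there is a designated finite set of at least $kN/2$ switches, disjoint from each other and from all openings.
\end{description}

\begin{lemma}
\label{lem:schedule}
For all $k,m\ge 0$ there is a $(k,m)$-schedule with $P_k(m)$ packs, where $P_k(m)=2$ if $k=0$ or $m=0$, and otherwise
\[
P_k(m)=P_k(m-1)\cdot P_{k-1}\bigl(P_k(m-1)\bigr).
\]
\end{lemma}

\begin{proof}
If $k=0$ or $m=0$, no switches are required. We use pack times $0$ and $2$, and lifetimes of length $3$.

Otherwise, by induction on $k$ and then on $m$, let $S'$ be a $(k,m-1)$-schedule with $f=P_k(m-1)$ packs, and let $S''$ be a $(k-1,f)$-schedule with $g=P_{k-1}(f)$ packs. Translate $S'$ so that its lifetimes, openings, and designated switches all lie in some interval $[0,T]$, and let $x_1<\dots<x_f$ be its pack times. Let $L>\max(T+1,f)$ be a large number; we will impose finitely many further lower bounds on it. For each pack time $y$ of $S''$, we perform the following steps:
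\begin{itemize}
\item Make a copy of $S'$, translated by $Ly$, with unchanged keys. Call its tokens \emph{local}.
\item For each $i=1,\dots,f$, take the token of type $i$ in the pack of $S''$ at time $y$. If it has lifetime $[y,e]$ and key $(d_1,\dots,d_k)$, create a \emph{global} token with lifetime $[Ly+x_i,Le]$ and key
\[
(1/m,\,Ld_1,\dots,Ld_k).
\]
Add this token to the $i$th pack of the copy of $S'$.
\end{itemize}
The new keys are increasing, because $Ld_1=L/i>1$. The copies of $S'$ occupy intervals $[Ly,Ly+T]$ that are more than one unit apart. Thus we have $fg$ packs, satisfying (S1), in which the global tokens are the ones of type $m$. Property (S2) is inherited by the local tokens. It holds for the global tokens because
\[
Le>Ly+Ld_k+L>(Ly+x_i)+Ld_k+1.
\]
To prove (S3) we find switches of three kinds.

First, consider a designated switch of a copy of $S'$. It avoids the openings of this copy and of all other copies. Let local token $j$ win, within its copy, at an endpoint $\lambda$ of this switch. No token of another copy is alive at time $\lambda$. If a global token $u$ is alive, then $j$ outranks it, with $d(j,u)=1/m\le 1$. Because $\lambda$ is not in the opening of the pack of $u$, we have $\lambda-s_u>1$, and (B) holds. So $j$ still wins. This gives at least $g\cdot kf(m-1)/2$ switches, all within the intervals $[Ly,Ly+T]$.

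Second, consider a designated switch of $S''$, multiplied by $L$. It avoids all of the intervals $[Ly,L(y+1)]$, so it meets no opening and no lifetime of a local token. The common first entry $1/m$ has no effect on the competition among global tokens. If we discard this entry and divide all times and keys by $L$, the global tokens become the tokens of $S''$, with start times changed by at most $T/L$. For large $L$ this change preserves the wins at the endpoints of all designated switches. This gives at least $(k-1)fg/2$ more switches.

Third, we find new switches after each copy of $S'$ has ended. Fix a pack time $y$ of $S''$, an index $i\le f$, and a number $\theta$ with $1/(i+1)<\theta<1/i$. Let $j$ be the global token that starts at $Ly+x_i$. We claim that $j$ wins at $\lambda=L(y+\theta)$, once $L$ is large enough that $L\theta-T>L/(i+1)$. We have $0<\lambda-s_j<L/i$, and (S2) for $S''$ gives $\lambda<L(y+1)<e_j-D_j$. No local token is alive at time $\lambda$. Any other living token $u$ comes from a token of $S''$, of some type $i'$, whose pack time is at most $y$. The second entries of the keys of $j$ and $u$ are $L/i$ and $L/i'$.
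\begin{itemize}
\item If $i'>i$, then $j$ outranks $u$, and
\[
d(j,u)=L/i'\le L/(i+1)<L\theta-T\le\lambda-s_u.
\]
So (B) holds.
\item If $i'\le i$, then $d(j,u)\ge L/i>\lambda-s_j$. Also, $u$ starts either in an earlier copy of $S'$ or at $Ly+x_{i'}$ with $i'<i$, so $s_u<s_j$. So (A) holds.
\end{itemize}
This proves the claim. Applying it to two values of $\theta$ for each $i$, we see $f$ different tokens win twice each, in the order $i=f,f-1,\dots,1$. This gives $f-1$ disjoint switches within the open interval $\bigl(Ly+T,L(y+1)\bigr)$, which meets no opening and no switch of the first two kinds.

Since $f\ge 2$, we have $f-1\ge f/2$. The total number of switches is therefore at least
\[
\frac{kfg(m-1)}{2}+\frac{(k-1)fg}{2}+\frac{fg}{2}=\frac{k\cdot fgm}{2},
\]
and $fgm$ is the number of tokens.
\end{proof}

\begin{lemma}
\label{lem:tokens}
For every $n\ge 4$ there is a token system with at most $n$ tokens and at least $n\alpha(n)/32$ disjoint switches.
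\end{lemma}

\begin{proof}
We first show by induction that $4P_k(m)\le A_{k+2}(2m+4)$. When $k=0$ or $m=0$, the left side is $8$ and the right side is at least $A_2(4)=16$. Otherwise, let $f=P_k(m-1)$, $x=A_{k+2}(2m+2)$, and $y=A_{k+1}(x)$. By induction, $y\ge x\ge 4f\ge 2f+4\ge 8$, and
\[
4P_k(m)\le f\,A_{k+1}(2f+4)\le y^2\le 2^y\le A_{k+1}(y)=A_{k+2}(2m+4).
\]

Now let $k=\max\bigl(1,\alpha(n)-7\bigr)$, so that $k\ge\alpha(n)/8$. The $(k,1)$-schedule of Lemma~\ref{lem:schedule} has $N=P_k(1)$ tokens. If $k=1$, then $N=4\le n$. If $k>1$, then $k+6<\alpha(n)$, and $N\le A_{k+2}(6)\le A_{k+6}(k+6)<n$. Take $\lfloor n/N\rfloor$ copies of this schedule, translated into disjoint ranges of time. Together they have between $n/2$ and $n$ tokens, and at least $kn/4$ disjoint switches.
\end{proof}

\section{From schedules to trajectories}

The rules for winning were chosen to describe comparisons between sums of powers of a large number $K$. For a token $j$ with key $(d_1,\dots,d_\ell)$, and a time $\lambda$, define
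\[
\tau_j=-\bigl(K^{-d_1}+\dots+K^{-d_\ell}\bigr),\qquad
\beta_j=K^{s_j-\lambda},\qquad
\gamma_j=K^{\lambda-e_j}.
\]
One may think of these as a fixed priority, a bonus that fades after the token starts, and a penalty that grows as its end approaches.

\begin{lemma}
\label{lem:powers}
Suppose that $j$ wins at time $\lambda$. Then $\tau_j$, $\beta_j$, and $\gamma_j$ tend to zero as $K\to\infty$. For every other token $u$ alive at time $\lambda$, we have $s_u<\lambda$, the numbers $\tau_u$ and $\beta_u$ tend to zero, and for all large $K$,
\[
\tau_j+\beta_j-\gamma_j>\tau_u+3\beta_u.
\]
\end{lemma}

\begin{proof}
Each of (A) and (B) implies that $s_u<\lambda$, and the limits follow from the definitions. Let $d=d(j,u)$. The common initial entries of the two keys cancel in $\tau_j-\tau_u$, so $|\tau_j-\tau_u|=O(K^{-d})$, and if $j$ outranks $u$ then $\tau_j-\tau_u=(1+o(1))K^{-d}$. Also $\gamma_j=o(K^{-d})$, because $e_j-\lambda>D_j\ge d$.

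In case (A), both $\beta_u$ and $K^{-d}$ are $o(\beta_j)$, so $\beta_j$ dominates the difference between the two sides of the inequality. In case (B), $\beta_u=o(K^{-d})$, so $\tau_j-\tau_u$ eventually exceeds $3\beta_u+\gamma_j$.
\end{proof}

\begin{lemma}
\label{lem:functions}
For every $n\ge 4$ there are at most $n$ real functions of the form
\[
g_j(t)=\frac{a_j-b_jt}{(t-x_j)^2},
\]
and at least $n\alpha(n)/32$ disjoint closed intervals, with the following properties. At each endpoint of each interval all the functions are defined, and one of them, the \emph{leader}, is positive and strictly larger than all the others. The two endpoints of each interval have different leaders.
\end{lemma}

\begin{proof}
For each token $j$ of Lemma~\ref{lem:tokens}, let $a_j=1+\tau_j$, $b_j=K^{-e_j}$, and $x_j=K^{s_j}$. Map the switches to intervals by the substitution $t=K^\lambda$, under which
\[
G_j:=t^2g_j(t)=\frac{1+\tau_j-\gamma_j}{(1-\beta_j)^2}.
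\]
Let $j$ win at $\lambda$. No token starts at $\lambda$, by Lemma~\ref{lem:powers}, so all these values are defined. We have $G_j\to 1$ as $K\to\infty$. A token $u$ with $\lambda<s_u$ has $G_u\to 0$, and a token with $\lambda>e_u$ has $G_u<0$. For any other token $u$ alive at time $\lambda$, and for large $K$, Lemma~\ref{lem:powers} gives
\begin{align*}
G_j&\ge(1+\tau_j-\gamma_j)(1+2\beta_j)\ge 1+\tau_j-\gamma_j+\beta_j\\
&>1+\tau_u+3\beta_u\ge(1+\tau_u)(1+3\beta_u)\ge G_u.
\end{align*}
Here we used $1+2\beta\le(1-\beta)^{-2}\le 1+3\beta$ for small $\beta>0$, together with $1+\tau_j-\gamma_j\ge 1/2$ and $0<1+\tau_u\le 1$. So the winner is the leader. There are finitely many endpoints, and one large value of $K$ works for all of them.
\end{proof}

We now identify the plane with the complex numbers. For every angle $\phi$, the trajectories $\exp(\ii\phi)(1+\ii t)$ and $\exp(\ii\phi)(1-\ii t)$ have unit speed, and at time $t$ they lie on the circle of radius $\sqrt{1+t^2}$ about the origin. In space-time, they are the two rulings of a hyperboloid. Our tokens will move near the second ruling, and our cluster along the first.

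It is convenient to \emph{normalize} the positions at time $t$ by dividing them by $1+\ii t$. This is an orientation-preserving similarity, so it does not affect the Delaunay triangulation, and it turns the trajectories of the first ruling into fixed points of the unit circle. We measure how far a normalized point $w\ne 1$ intrudes into this circle by the Poisson kernel
\[
H(w)=\frac{1-|w|^2}{|1-w|^2}.
\]
For $c>-1$, let $\Gamma_c$ be the circle with center $c/(1+c)$ and radius $1/(1+c)$. It passes through $1$ with a vertical tangent, and $\Gamma_0$ is the unit circle. Completing the square shows that a point $w\ne 1$ is inside, on, or outside $\Gamma_c$ according as $H(w)>c$, $H(w)=c$, or $H(w)<c$.

\begin{lemma}
\label{lem:trajectory}
Let $a$, $b$, and $x$ be real numbers. For all sufficiently small $|\epsilon|$ there is a unit-speed point $p^\epsilon$ such that, for each fixed $t\ne x$,
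\[
\lim_{\epsilon\to 0}\ \frac{1}{\epsilon}\,H\!\left(\frac{p^\epsilon(t)}{1+\ii t}\right)=\frac{a-bt}{(t-x)^2}.
\]
\end{lemma}

\begin{proof}
Let $\delta=4\epsilon/(1+x^2)$, $\eta=\delta b/2$, and $\rho=\sqrt{1-\eta^2-\delta a}$, and define
\[
p^\epsilon(t)=\frac{1+\ii x}{1-\ii x}\,\bigl(\rho-\ii(t+\eta)\bigr).
\]
The first factor has modulus one, so this point has unit speed. The value of $H$ in the statement equals
\[
\frac{1+t^2-|p^\epsilon(t)|^2}{|1+\ii t-p^\epsilon(t)|^2},
\]
and its numerator is exactly $1-\rho^2-\eta^2-2\eta t=\delta(a-bt)$. As $\epsilon\to 0$,
\[
1+\ii t-p^\epsilon(t)\ \to\ \frac{(1+\ii t)(1-\ii x)-(1+\ii x)(1-\ii t)}{1-\ii x}=\frac{2\ii(t-x)}{1-\ii x}.
\]
So the denominator tends to the nonzero number $4(t-x)^2/(1+x^2)$, and the limit follows.
\end{proof}

\section{Multiplying switches by a cluster}

So far, we can make the largest empty circle $\Gamma_c$ pass from one point to another $\Omega\bigl(n\alpha(n)\bigr)$ times. The next lemma turns each such circle into a fan of many Delaunay triangles.

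\begin{lemma}
\label{lem:fan}
Let $W$ be a finite set of points different from $1$, and suppose that $w\in W$ has $H(w)>0$ and $H(w)>H(w')$ for every other $w'\in W$. Fix $r\ge 2$, and let $z_h=\exp(\ii h\phi)$ for $h=1,\dots,r$. For all sufficiently small $\phi>0$ and all $h<r$, the triangle $z_hz_{h+1}w$ is counterclockwise, and all other points of $W\cup\{z_1,\dots,z_r\}$ are strictly outside its circumcircle.
\end{lemma}

\begin{proof}
Let $c=H(w)$. As $\phi\to 0$, the points $z_h$ and $z_{h+1}$ tend to $1$, and the direction from $z_h$ to $z_{h+1}$ tends to the upward vertical. Since $w$ lies on $\Gamma_c$ and differs from $1$, its real part is less than one. So the triangle is eventually counterclockwise, and its circumcircle $C$ tends to the circle through $w$ with a vertical tangent at $1$, which is $\Gamma_c$.

The other points of $W$ are strictly outside $\Gamma_c$, and so is $-1$, because $H(-1)=0$. For small $\phi$ they are all strictly outside $C$. In particular, $C$ is not the unit circle, and it meets the unit circle only at $z_h$ and $z_{h+1}$. The open arc between these two points that contains $-1$ is therefore entirely outside $C$, and this arc contains the remaining points $z_1,\dots,z_r$.
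\end{proof}

We now have all the parts of the Euclidean construction.

\begin{theorem}
\label{thm:euclid}
There is a constant $C>0$ such that, for all sufficiently large $n$, there are $n$ points in general position, each moving along a line in the plane at unit speed, whose Delaunay triangulation undergoes at least $Cn^2\alpha(n)$ flips.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:functions} with parameter $n'=\lfloor n/3\rfloor$, obtaining $N\le n'$ functions and at least $n'\alpha(n')/32$ intervals. Apply Lemma~\ref{lem:trajectory} to each function $g_j$, with a common $\epsilon>0$, to obtain unit-speed points $p_j$. If $\epsilon$ is small enough, then at each endpoint of each interval the normalized positions of these points satisfy the hypothesis of Lemma~\ref{lem:fan}, with the leader as $w$.

Let $r=n-N-3$, and add the cluster of unit-speed points
\[
q_h(t)=\exp(\ii h\phi)(1+\ii t),\qquad h=1,\dots,r,
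\]
with $\phi$ small enough for Lemma~\ref{lem:fan} to apply at every endpoint. At an endpoint with leader $j$, all of the triangles $q_hq_{h+1}p_j$ are then counterclockwise Delaunay triangles. Finally, add the three vertices of a triangle that translates at unit speed. Make it so large that these vertices avoid the finitely many closed circumdisks used above, and so that it has all other points in its interior from the first endpoint to the last. All of these properties survive small perturbations, so we may perturb the $n$ unit-speed points into general position.

Consider an interval whose endpoints have leaders $j$ and $j'$. At its start, the triangulation contains the $r-1$ counterclockwise triangles $q_hq_{h+1}p_j$. At its end it contains none of these oriented triangles, because the triangle to the left of each directed edge $q_hq_{h+1}$ has apex $p_{j'}\ne p_j$. The convex hull has the same three vertices throughout the interval, so these triangles can only be destroyed by flips, at most two at a time. The intervals are disjoint, so the total number of flips is at least
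\[
\frac{r-1}{2}\cdot\frac{n'\alpha(n')}{32}=\Omega\bigl(n^2\alpha(n)\bigr),
\]
as claimed.
\end{proof}

\begin{corollary}
The convex hull of $n$ points moving with constant velocities in three dimensions, and the farthest-point Voronoi diagram of $n$ unit-speed points in the plane, can each change $\Omega\bigl(n^2\alpha(n)\bigr)$ times.
\end{corollary}

\begin{proof}
If $p$ has unit speed, then $\bigl(p(t),|p(t)|^2-t^2\bigr)$ is an affine function of $t$. At each time this is a vertical translate of the usual lifting to a paraboloid, so the lower convex hull of the lifted points projects to the Delaunay triangulation. This proves the first claim.

For the second, repeat the construction with a small negative $\epsilon$, and omit the enclosing triangle. The leader now has $c=H(w)\in(-1,0)$, and both $-1$ and the other points of $W$ are strictly inside $\Gamma_c$. The proof of Lemma~\ref{lem:fan}, with inside and outside exchanged, shows that the circumcircle of each triangle $q_hq_{h+1}p_j$ encloses all other points. So these triangles belong to the dual triangulation of the farthest-point diagram. In general position this triangulation also changes only by flips and convex hull events, each destroying at most two triangles, and the same count applies.
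\end{proof}

\section{Empty squares}

For the $L_\infty$ metric, axis-parallel squares take the place of circles: two points form a Delaunay edge when they lie on the boundary of a square that contains no other point. In general position, Delaunay edges do not cross~\cite{AKRS}. Rotation by $45^\circ$ converts this structure to the one for the $L_1$ metric, and preserves (Euclidean) speed. Chew~\cite{Chew} proved that, for $n$ points moving with constant velocities, these Delaunay triangulations undergo $O\bigl(n^2\alpha(n)\bigr)$ changes. We match this bound by using the same token systems, with time reversed.

We work in a frame of reference that moves with velocity $(1,1)/\sqrt2$. A point at rest in this frame has unit speed. A point with velocity $(\mu,-\nu)$ in this frame has unit speed exactly when
\[
\mu^2+\nu^2+\sqrt2\,(\mu-\nu)=0.
\]
For $0<\nu<1$, the left side is negative at $\mu=0$ and positive at $\mu=\nu$, so there is a solution with $0<\mu<\nu$. Exchanging the two coordinates of a trajectory also preserves unit speed.

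\begin{lemma}
\label{lem:squares}
For every $n\ge 4$ there are at most $n$ unit-speed points and at least $n\alpha(n)/64$ disjoint closed time intervals with the following properties, in the moving frame. At each endpoint of each interval there is a closed square $[0,Y]^2$, with $Y>1/2$, that contains exactly one of the points. This point is in the relative interior of the top side at one endpoint of the interval, and in the relative interior of the right side at the other.
\end{lemma}

\begin{proof}
Translate the token system of Lemma~\ref{lem:tokens} so that all start times are negative. For each token $j$ let $\nu_j=K^{s_j}$, choose $\mu_j\in(0,\nu_j)$ as above, and define
\[
p_j(t)=(X_j,Y_j)=\bigl(\mu_j(t-K^{-e_j}),\ 1-\tau_j-\nu_jt\bigr).
\]
Map the switches to intervals by the substitution $t=K^{-\lambda}$, under which $Y_j=1-\tau_j-\beta_j$.

Let $j$ win at $\lambda$, and let $K\to\infty$. Then $0<X_j<\beta_j\to 0$ and $Y_j\to 1$, so $p_j$ is eventually in the relative interior of the top side of $[0,Y_j]^2$. A token $u$ with $\lambda>e_u$ has $X_u<0$. A token with $\lambda<s_u$ has $Y_u\to-\infty$. Any other living token eventually has $Y_u>Y_j$, by Lemma~\ref{lem:powers}. So for large $K$, at every endpoint, the winner is the only point in its square.

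Now exchange the two coordinates of each trajectory independently with probability $1/2$. The squares are symmetric under this exchange, so each still contains only its winner, on its top or right side. The two winners of an interval are different tokens, so they lie on different sides with probability $1/2$. For some outcome this happens for at least half of the intervals, and we keep those intervals.
\end{proof}

\begin{theorem}
\label{thm:squares}
The maximum number of changes in the $L_1$ or $L_\infty$ Delaunay triangulation of $n$ points moving with constant velocities in the plane is $\Theta\bigl(n^2\alpha(n)\bigr)$. The lower bound holds even if all points have unit speed, and even if we count only flips that occur at distinct times.
\end{theorem}

\begin{proof}
The upper bound is Chew's. For the lower bound, apply Lemma~\ref{lem:squares} with parameter $n'=\lfloor n/3\rfloor$, obtaining $N\le n'$ points $p_j$. Add $r=n-N$ points $q_h=(h\phi,-h\phi)$, for $h=1,\dots,r$, at rest in the moving frame, with $\phi>0$ small. Write $x(p)$ and $y(p)$ for the coordinates of a point $p$. Perturb all of the unit-speed trajectories, by an amount much smaller than $\phi$ over the range of times of the intervals, so that each nontrivial equation of the form
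\[
x(a)-x(b)=y(c)-y(d)
\]
holds at most once, and no two inequivalent ones hold at the same time. Here $a,b,c,d$ are any of the points, not necessarily distinct. This is possible by the same dimension count as in the Euclidean case.

Fix $h<r$. Let $o=\bigl(x(q_h),y(q_{h+1})\bigr)$, a linearly moving point that stays near the origin, and let $Q$ be the closed quadrant above and to the right of $o$. Throughout our range of times, $q_h$ is on the left boundary of $Q$ and $q_{h+1}$ is on its bottom boundary, both at distance about $\phi$ from $o$, and no other cluster point is in $Q$. Call an interval \emph{good} if no point $p_j$ meets the horizontal, vertical, or slope-one line through $o$ during that interval. Each point meets each of these lines at most once, so all but at most $3N$ intervals are good.

During a good interval, the set of points $p_j$ in $Q$ above its diagonal does not change, and neither does the set below its diagonal. Let $U(t)$ be the minimum of $y(p_j)-y(o)$ over the first set, and let $V(t)$ be the minimum of $x(p_j)-x(o)$ over the second. For small $\phi$, Lemma~\ref{lem:squares} implies that both sets are nonempty, that $1/2<U<V$ at one endpoint, and that $1/2<V<U$ at the other. By continuity, $U=V$ at some intermediate time. Their common value exceeds $1/2$, because $U$ is a minimum of affine functions and hence concave.

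At this time, the square with lower left corner $o$ and side length $U$ has empty interior. It has $q_h$, $q_{h+1}$, and two points $p_j$ and $p_u$ in the relative interiors of its left, bottom, top, and right sides, respectively. By our perturbation, it contains no other point, and the affine function
\[
\bigl(x(p_u)-x(q_h)\bigr)-\bigl(y(p_j)-y(q_{h+1})\bigr)
\]
changes sign at this time. When it is slightly negative, a nearby square touches $q_h$ and $p_u$ and contains no other point. When it is slightly positive, a nearby square does the same for $q_{h+1}$ and $p_j$. The segments $q_hp_u$ and $q_{h+1}p_j$ cross, so one replaces the other in a flip.

Different intervals give different times, and different values of $h$ give inequivalent equations, which also hold at different times. The number of flips at distinct times is therefore at least
\[
(r-1)\left(\frac{n'\alpha(n')}{64}-3n'\right),
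\]
which is $\Omega\bigl(n^2\alpha(n)\bigr)$ because $\alpha$ is unbounded.
\end{proof}

\section{Conclusions}

We have shown that straight-line motion at unit speed is enough to make a Delaunay triangulation change superquadratically often. For the $L_1$ and $L_\infty$ metrics this settles the worst case at $\Theta\bigl(n^2\alpha(n)\bigr)$. For the Euclidean metric it rules out a quadratic upper bound, but we have not determined the exact order of growth, which lies between our $\Omega\bigl(n^2\alpha(n)\bigr)$ and Rubin's $O(n^{2+\varepsilon})$.

A related question is whether different speeds allow more changes. Four unit-speed points in general position are cocircular at most three times~\cite{Rubin}, and correspondingly two of the functions of Lemma~\ref{lem:functions} cross at most three times. With arbitrary constant velocities, four cocircularities become possible, and Davenport--Schinzel sequences of order four can have length $\Theta(n2^{\alpha(n)})$~\cite{SA}. Can points moving with constant velocities cause $\Omega(n^2 2^{\alpha(n)})$ flips of the Euclidean Delaunay triangulation?

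\end{document}
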